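\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm*}{Main theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\hT}{\widehat{T}}
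\newcommand{\hH}{\widehat{H}}
\newcommand{\hs}{\widehat{\sigma}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title{Segal's approximation theorem for blow-ups of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be obtained from a smooth projective toric variety by a sequence of blow-ups along arbitrary smooth centres, and let $C$ be a compact Riemann surface. We prove that the space of holomorphic maps $C\to X$ whose image is not contained in the exceptional locus has the integral homology of the space of continuous maps, in a range of degrees that grows linearly with the curve class inside an explicit open cone. This establishes a form of the Cohen--Jones--Segal conjecture, in every genus, for all rational surfaces, for wonderful compactifications of arrangements, and for the moduli spaces $\overline{M}_{0,n}$. The maps may be free, based, or have prescribed jets.
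\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be a compact connected Riemann surface of genus $g$. The holomorphic maps of degree $d$ from $C$ to $\PP^N$ form a finite dimensional space, which sits inside the space of all continuous maps of degree $d$. Segal \cite{segal} proved that the inclusion
\begin{equation*}
\Hol_d(C,\PP^N)\longrightarrow \Map_d(C,\PP^N)
\end{equation*}
is an isomorphism in homology in degrees less than $(d-2g)(2N-1)$.

The same comparison makes sense for any smooth projective variety $X$ and any class $\beta\in H_2(X,\ZZ)$. One asks whether $\Hol_\beta(C,X)\to\Map_\beta(C,X)$ is a homology isomorphism in a range of degrees that tends to infinity with $\beta$, at least when $\beta$ stays in a suitable open cone. This problem was studied by Cohen, Jones and Segal \cite{cjs}. The expectation that the answer is positive for Fano varieties and their relatives now carries their names, and is regarded as a topological counterpart of the Batyrev--Manin conjectures; see \cite{tanimoto} for a survey.

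The classical positive answers concern targets with a large group of symmetries: Grassmannians and flag varieties \cite{kirwan, bhmm}, toric varieties \cite{guest}, and certain varieties with a dense orbit under a solvable group \cite{bhm}. A blow-up usually destroys these symmetries. For the blow-up of $\PP^N$ at finitely many points, Das and Tosteson \cite{dastosteson} compared holomorphic maps with the continuous maps that meet the exceptional divisors positively. For based maps from $\PP^1$ they passed from there to all continuous maps by moving the points onto a line and using \cite{bhm}. They left open the cases of free maps and of higher genus \cite[\S 1.5]{dastosteson}. Their method was extended to based rational curves on quartic del Pezzo surfaces in \cite{dltt}. A stabilized form of the problem, for spheres in rationally connected varieties, is the subject of \cite{spheres}.

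In this article we treat blow-ups along arbitrary smooth centres, any number of times and in any genus. Let
$$X=X_r\longrightarrow X_{r-1}\longrightarrow\cdots\longrightarrow X_0$$
be a tower in which $X_0$ is a smooth projective toric variety and each arrow is the blow-up of a smooth, possibly disconnected, subvariety. Let $\cE_0$ be the set of pullbacks to $X$ of the invariant prime divisors of $X_0$. For $i\geq 1$ let $\cE_i$ be the set of pullbacks of the components of the $i$-th exceptional divisor. We measure the size of a curve class by
\begin{equation}\label{eq: ell}
\ell(\beta)=\min_{0\leq i\leq r}\ \min_{E\in\cE_i}\Big(E\cdot\beta-\sum_{j>i}\sum_{E'\in\cE_j}E'\cdot\beta\Big)\ .
\end{equation}
The inequality $\ell>0$ defines a nonempty open convex cone in $H_2(X,\RR)$. We write $\Hol^\circ_\beta(C,X)$ for the space of holomorphic maps of class $\beta$ whose image is not contained in the exceptional locus of $X\to X_0$. Our result is the following; Theorem \ref{thm: main} also allows base points and prescribed jets.

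\begin{mainthm*}
Let $k\geq 1$ and assume that $\ell(\beta)\geq (r+1)(2k+1)+2g-1$. Then
$$H_j(\Hol^\circ_\beta(C,X),\ZZ)\longrightarrow H_j(\Map_\beta(C,X),\ZZ)$$
is an isomorphism for $j<k$ and is surjective for $j=k$.
\end{mainthm*}

For example, blow up $\PP^N$ along disjoint smooth connected subvarieties $Z_1,\ldots,Z_t$, and consider curves of degree $d$ that meet the exceptional divisors $n_1,\ldots,n_t$ times. The hypothesis then says that the numbers $n_a$ and $d-\sum_a n_a$ are at least $4k+2g+1$. When the $Z_a$ are points, this gives the extension to free maps and to higher genus sought in \cite{dastosteson}, in the cone where these numbers are positive. Other targets covered by the theorem are all rational surfaces, the wonderful compactifications of arrangements, and the moduli spaces $\overline{M}_{0,n}$. No positivity of $-K_X$ is assumed, and the centres may be of general type or have any fundamental group.

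The proof is an induction along the tower, for a statement which includes interpolation of jets. We present a blow-up as a torus quotient of an open subset of a deformation to the normal cone, so that two operations have to be understood. The first is the removal of a subvariety of codimension at least two. It is handled by a homological form of inclusion-exclusion, based on Vassiliev's resolution of discriminants \cite{vassiliev}.

The second operation, the deformation to the normal cone, is the heart of the matter. A curve in the new space is a curve in the old one, together with a divisor of $C$ that it sends into the centre. Following an idea of \cite{dastosteson}, we first let the curve become continuous while the divisor stays effective. It remains to drop the effectivity of the divisor. We do this by thickening the centre, without changing its homotopy type, until its complement has real codimension two. The requirement that the divisor be sent into the centre then says that a pair of sections avoids a set of real codimension four, and inclusion-exclusion applies a second time.

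\subsection*{Perspectives}

Our cone is in general smaller than the cone of movable curves, and we prove nothing about the remaining classes. For based rational curves on del Pezzo surfaces of degree four and five, larger cones are obtained in \cite{dastosteson, dltt}. We have not tried to optimize the range of degrees, and we do not address homotopy groups. The inductive step does not use the toric structure of $X_0$, and it would be interesting to find other varieties from which the induction can start.

\subsection*{Outline}

The topological tools are developed in \S\ref{sec: topology}. In \S\ref{sec: flexible} we introduce the property that is carried through the induction, and show that it survives the two operations above. The main theorem and its special cases are deduced in \S\ref{sec: main}.

\section{Inclusion-exclusion for spaces of sections}\label{sec: topology}

This section is purely topological. Its outcome is Proposition \ref{prop: inclusion exclusion}, which compares sections that avoid a closed set once sections that pass through finitely many given points have been compared.

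\subsection{Homology with supports}

Homology is singular homology with integer coefficients. A map of chain complexes is a \emph{$k$-equivalence} if its cone has no homology in degrees $\leq k$, that is, if it induces an isomorphism on $H_j$ for $j<k$ and a surjection on $H_k$. A map of spaces is a $k$-equivalence if the induced map on chains is one.

For a locally closed subset $K$ of a space $P$ we set $C_\bullet(P|K)=C_\bullet(O,O\setminus K)$, where $O$ is an open set in which $K$ is closed. By excision its homology $H_\bullet(P|K)$ does not depend on $O$. If $K'$ is closed in $K$, there is a long exact sequence
\begin{equation}\label{eq: les}
\cdots\longrightarrow H_{j+1}(P|K')\longrightarrow H_j(P|K\setminus K')\longrightarrow H_j(P|K)\longrightarrow H_j(P|K')\longrightarrow\cdots
\end{equation}
and there is a Mayer--Vietoris sequence for the union of two closed sets. If $P$ is an oriented manifold of dimension $p$, duality identifies $H_j(P|K)$ with the compactly supported sheaf cohomology group $H_c^{p-j}(K)$, compatibly with restriction to closed subsets.

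Manifolds are smooth and second countable. We say that a subset of a manifold $B$ has \emph{codimension $\geq c$} if it is contained in a countable union of submanifolds of real codimension $\geq c$. The \emph{dimension} of a separable metric space is its inductive dimension, for which we refer to \cite{hurewiczwallman}. It is at most the Hausdorff dimension. Hence a subset of codimension $\geq c$ in $B$ has dimension $\leq \dim B-c$, and so does its image under any smooth map to another manifold.

\subsection{Tame maps}

We will have to argue fibre by fibre with maps that are not fibrations.

\begin{defi}
Let $B$ be a manifold. A continuous map $P\to B$ is \emph{tame} if every fibre $P_x$ has an open neighbourhood that admits an open embedding into $B\times P_x$, over $B$, extending the identity of $P_x$.
\end{defi}

Locally trivial bundles are tame. Submersions of manifolds are tame, by the tubular neighbourhood theorem. Tameness is local on $B$, and it is preserved by base change and by restriction to an open subset of $P$. For $K\subset B$ we write $P_K$ for the preimage of $K$. The next statement is a homological relative of Weiss's lemma on microfibrations \cite{weiss}.

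\begin{prop}\label{prop: fibrewise}
Let $P\to B$ and $Q\to B$ be tame, let $k\geq -1$, and let $f:P\to Q$ be a map over $B$ that is a $k$-equivalence on every fibre.
\begin{enumerate}[1)]
\item For every locally closed $K\subset B$ of codimension $\geq c$, the map $C_\bullet(P|P_K)\to C_\bullet(Q|Q_K)$ is a $(k+c)$-equivalence.
\item The map $f$ is a $k$-equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
The second point is the case $K=B$ of the first. Let $b=\dim B$ and let $h_\bullet(K)$ be the homology of the cone of $C_\bullet(P|P_K)\to C_\bullet(Q|Q_K)$. We prove that
\begin{equation}\label{eq: vanishing}
\dim K\leq e\quad\Longrightarrow\quad h_j(K)=0\ \mbox{ for }\ j\leq k+b-e\ .
\end{equation}

We begin with a point $K=\{x\}$. Choose a chart centred at $x$. By tameness, $P_x$ has arbitrarily small open neighbourhoods $O$ which, viewed in $B\times P_x$, are star-shaped in the direction of $B$. Such an $O$ deformation retracts onto $P_x$. Cap product with the pullback of a generator of $H^b(B,B\setminus\{x\})$ gives a map
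$$H_j(P|P_x)=H_j(O|P_x)\longrightarrow H_{j-b}(O)= H_{j-b}(P_x)\ ,$$
which is an isomorphism by excision and the K\"unneth formula. The same holds for $Q$. The two isomorphisms commute with $f$, because $O$ may be chosen so that $f(O)$ lies in the corresponding neighbourhood of $Q_x$. Hence $h_j(\{x\})=0$ for $j\leq k+b$.

We now prove \eqref{eq: vanishing} by induction on $e$, starting from the empty set and $e=-1$. Let $e\geq 0$ and $j\leq k+b-e$. Suppose first that $K$ is compact and that $\alpha\in h_j(K)$ is nonzero. For a totally ordered family of compact sets $K_i$ we have $h_j(\bigcap K_i)=\varinjlim h_j(K_i)$, since homology commutes with increasing unions of open sets. By Zorn's lemma there is a minimal compact set $K_0\subset K$ on which $\alpha$ is nonzero. It has at least two points by the previous paragraph. We can therefore write $K_0=K_1\cup K_2$, where $K_1$ and $K_2$ are proper closed subsets and $\dim(K_1\cap K_2)\leq e-1$. In the exact sequence
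$$h_{j+1}(K_1\cap K_2)\longrightarrow h_j(K_0)\longrightarrow h_j(K_1)\oplus h_j(K_2)$$
the first group vanishes by induction. This contradicts the minimality of $K_0$.

In general, since chains have compact support, every class in $h_j(K)$ comes from $h_j(U)$ for a relatively compact open subset $U$ of $K$. After enlarging $U$ we may assume that its boundary in $K$ has dimension $\leq e-1$. Then $h_j(U)=0$, by the exact sequence $h_{j+1}(\partial U)\to h_j(U)\to h_j(\overline{U})$.
\end{proof}

\begin{rem}\label{rem: general position}
Taking $P=\varnothing$ and $k=-1$, we see that $Q\setminus Q_K\to Q$ is a $(c-1)$-equivalence whenever $Q\to B$ is tame and $K\subset B$ is closed of codimension $\geq c$.
\end{rem}

\subsection{Ample families}

Let $\cW\to C$ be a smooth fibre bundle. We fix a finite set $F\subset C$, possibly empty, and a point $\varphi(c)\in\cW_c$ for each $c\in F$. We denote by
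$$\Gamma=\Gamma(\cW)_\varphi$$
the space of continuous sections that agree with $\varphi$ on $F$, with the compact-open topology. A \emph{family} is a space $P$ with a continuous map $P\to\Gamma$. The value at $c$ of the section attached to $x\in P$ is written $x(c)$.

Let $\Conf_q$ be the space of $q$-tuples of distinct points of $C\setminus F$, and let $\cW^{(q)}$ be its preimage in $\cW^q$. A family has evaluation maps
$$e_q:P\times\Conf_q\longrightarrow\cW^{(q)}\ .$$
The fibre of $e_q$ over $w$ is the subspace $P_w\subset P$ of elements whose section passes through the $q$ points of $w$. For $q=0$ this is $P$ itself.

\begin{defi}\label{defi: ample}
A family $P$ is \emph{$M$-ample} if $e_q$ is tame for all $q\leq M$, and if there is a sequence of maps $P_1\to P_2\to\cdots\to P$, where the $P_i$ are oriented finite dimensional manifolds, with the following properties.
\begin{enumerate}[1)]
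\item The maps $P_i\times\Conf_q\to\cW^{(q)}$ are smooth submersions for $q\leq M$.
\item For every $N\geq 0$ and every open set $O\subset P\times\RR^N$, with preimages $O_i\subset P_i\times\RR^N$, we have $\varinjlim H_\bullet(O_i)=H_\bullet(O)$.
\end{enumerate}
\end{defi}

In particular, an oriented manifold $P$ for which $e_0,\ldots,e_M$ are smooth submersions is $M$-ample.

\begin{lem}\label{lem: ample}
\phantom{}
\begin{enumerate}[1)]
\item For the family $\Gamma$ the maps $e_q$ are locally trivial bundles, and $\Gamma$ is $M$-ample for every $M$.
\item Let $\mathcal{L}\to C$ be a vector bundle and let $V$ be a finite dimensional affine space of smooth sections of $\mathcal{L}$ that all agree on $F$. Assume that $V\to\mathcal{L}_{c_1}\oplus\cdots\oplus\mathcal{L}_{c_M}$ is surjective for every $(c_1,\ldots,c_M)\in\Conf_M$. Then $V\times\Gamma$ is an $M$-ample family of sections of $\mathcal{L}\times_C\cW$.
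\end{enumerate}
\end{lem}

\begin{proof}
\begin{enumerate}[1)]
\item A point $w\in\cW^{(q)}$ can be moved to any nearby point $w'$ by an automorphism of $\cW$ that covers a diffeomorphism of $C$, is the identity over $F$, and depends continuously on $w'$. This trivializes $e_q$ near $w$.

Embed $\cW$ in $C\times\RR^n$ over $C$, and choose an open fibrewise tubular neighbourhood $\mathcal{N}$, with its vector bundle projection $\mathcal{N}\to\cW$. The space $\Gamma(\mathcal{N})_\varphi$ deformation retracts onto $\Gamma$ over $\Gamma$. Thus an open subset of $\Gamma\times\RR^N$ has the same homology as its preimage in $\Gamma(\mathcal{N})_\varphi\times\RR^N$. Moreover $\Gamma(\mathcal{N})_\varphi$ is open in the affine Banach space $\mathbb{A}$ of continuous maps $C\to\RR^n$ with the prescribed values on $F$.

Embed $C$ in $\RR^3$, let $\mathbb{A}_i\subset\mathbb{A}$ consist of the restrictions of polynomial maps of degree $\leq M+|F|+i$, and set $P_i=\mathbb{A}_i\cap\Gamma(\mathcal{N})_\varphi$. Lagrange interpolation gives the first property of Definition \ref{defi: ample}. The union of the $\mathbb{A}_i$ is dense, and the homology of an open subset of a normed affine space can be computed with affine simplices whose vertices lie in a given dense affine subspace (see also \cite{palais}). This gives the second property.
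\item The evaluation maps of $V$ are bundles of affine spaces, so those of $V\times\Gamma$ are locally trivial. We use the manifolds $V\times P_i$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Removing a discriminant}

Let $\Sigma\subset\cW$ be a closed subset of codimension $\geq 4$ that contains none of the points $\varphi(c)$. For a family $P$ we let $P^\circ\subset P$ be the open set of elements whose section avoids $\Sigma$.

\begin{prop}\label{prop: inclusion exclusion}
Let $k\geq 1$ and let $P$ be a $(2k+1)$-ample family. Assume that $P_w\to\Gamma_w$ is a $k$-equivalence for all $0\leq q\leq k$ and all $w\in\cW^{(q)}$. Then $P^\circ\to\Gamma^\circ$ is a $k$-equivalence.
\end{prop}

\begin{proof}
For $x\in P$ let $K_x=\{c\in C\, ,\, x(c)\in\Sigma\}$, a compact subset of $C\setminus F$. The discriminant $\nabla=P\setminus P^\circ$ is the set where $K_x\neq\varnothing$. We use the same notation for the family $\Gamma$.
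\begin{enumerate}[a)]
\item We first resolve the discriminant. Embed $C$ in $\RR^3$ and let $\iota:C\to\RR^N$ be given by all monomials of degree $1,\ldots,2k$. For $K\subset C$ compact and $q\leq k$, let $\Delta_q(K)$ be the union of the convex hulls of the subsets of $\iota(K)$ with at most $q$ elements.

Polynomials of degree $\leq 2k$ interpolate values at $2k$ points, and first order jets at $k$ points. Consequently a point of $\Delta_k(C)$ is in a unique way a convex combination with positive coefficients of at most $k$ points of $\iota(C)$, which we call its vertices. For the same reason, the points with exactly $q$ vertices, none of them in $F$, form a submanifold $\Delta^\circ_q\subset\RR^N$ of dimension $3q-1$.

We set
$$R_q(P)=\{(x,y)\in P\times\RR^N\, ,\, y\in\Delta_q(K_x)\}\ .$$
These sets are closed, because $C$ is compact. They satisfy $\varnothing=R_0(P)\subset\cdots\subset R_k(P)\subset\nabla\times\mathbb{B}$, where $\mathbb{B}$ is a closed ball containing $\iota(C)$. The K\"unneth isomorphism and restriction give a map, natural in the family $P$,
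$$\theta_P:H_j(P|\nabla)\simeq H_{j+N}(P\times\RR^N|\nabla\times\mathbb{B})\longrightarrow H_{j+N}(P\times\RR^N|R_k(P))\ .$$

\item We show that $\theta_P$ is an isomorphism for $j\leq k+1$, for every $(2k+1)$-ample family. By the second property of Definition \ref{defi: ample}, we may assume that $P$ is an oriented manifold of dimension $p$ and that $e_q$ is a smooth submersion for $q\leq 2k+1$. By duality, $\theta_P$ is then the pullback $H_c^{p-j}(\nabla)\to H_c^{p-j}(R_k(P))$ along the proper surjection $\pi:R_k(P)\to\nabla$.

Let $\mathcal{R}$ be the cone of $\ZZ_\nabla\to R\pi_*\ZZ$. By proper base change, the stalk of $\mathcal{H}^b(\mathcal{R})$ at $x$ is the reduced cohomology group $\widetilde{H}^b(\Delta_k(K_x))$. The space $\Delta_k(K_x)$ is a simplex if $|K_x|\leq k$. It has dimension $\leq k-1$ if $K_x$ is finite, and dimension $\leq 3k-1$ in all cases.

The set $\nabla_q$ where $|K_x|\geq q$ is the projection of $e_q^{-1}(\Sigma^q)$. For $q\leq 2k+1$ it therefore has dimension $\leq p+2q-4q=p-2q$. The stalks of $\mathcal{H}^b(\mathcal{R})$ vanish outside $\nabla_{k+1}$ if $b\leq k-1$, outside $\nabla_{2k+1}$ if $k\leq b\leq 3k-1$, and everywhere if $b\geq 3k$.

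A sheaf on $\nabla$ whose stalks vanish outside a set of dimension $\leq e$ has no compactly supported cohomology in degrees $>e$. Indeed, by filtered colimits and extensions one reduces to a sheaf generated by one local section. Such a sheaf is extended by zero from the locally closed set where its stalks are nonzero, and this set has dimension $\leq e$. Since
$$(p-2(k+1))+(k-1)=(p-2(2k+1))+(3k-1)=p-k-3\ ,$$
we get $H^i_c(\nabla,\mathcal{R})=0$ for $i\geq p-k-2$. Hence $\pi^*$ is an isomorphism in degrees $\geq p-k-1$, as claimed.

\item We compare $P$ with $\Gamma$ one stratum at a time. Let $1\leq q\leq k$ and let $\tau:U\to\Delta^\circ_q$ be an open tubular neighbourhood in $\RR^N$. Let $B$ be the manifold whose points consist of a point $y\in U$ and a point of $\cW$ above each of the $q$ vertices of $\tau(y)$. Evaluation gives maps
$$P\times U\longrightarrow B\quad\mbox{ and }\quad\Gamma\times U\longrightarrow B\ .$$
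Locally on $B$ they are base changes of $e_q$, so they are tame, with fibres $P_w$ and $\Gamma_w$.

Let $K\subset B$ be the closed set where $y\in\Delta_q^\circ$ and all $q$ points belong to $\Sigma$. It has codimension $\geq N-(3q-1)+4q\geq N+2$. Its preimages are $R_q(P)\setminus R_{q-1}(P)$ and $R_q(\Gamma)\setminus R_{q-1}(\Gamma)$. By Proposition \ref{prop: fibrewise}, the map between the chains with supports in these two sets is a $(k+N+2)$-equivalence. By \eqref{eq: les} and induction on $q$, the same holds for supports in $R_k(P)$ and $R_k(\Gamma)$.

Step b) applies to $P$, and to $\Gamma$ by Lemma \ref{lem: ample}. Thus $H_j(P,P^\circ)\to H_j(\Gamma,\Gamma^\circ)$ is an isomorphism for $j\leq k+1$. The map $P\to\Gamma$ is a $k$-equivalence by the case $q=0$ of the hypothesis, and the five lemma finishes the proof.\qedhere
\end{enumerate}
\end{proof}

\begin{rem}
The spaces $R_q(P)$ are Vassiliev's \cite{vassiliev}. Truncated resolutions were used to compare holomorphic and continuous maps by Mostovoy \cite{mostovoy} and Aumonier \cite{aumonier}, and the link between such filtrations and inclusion-exclusion is explained in \cite{petersen, dashowe}. What matters for us is that $P$ need not be a vector space, and that nothing has to be known about the homology of the spaces $P_w$ themselves.
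\end{rem}

\section{Flexible spaces of holomorphic sections}\label{sec: flexible}

We now turn to complex geometry. An integer $k\geq 1$ is fixed throughout this section, whose main results are Propositions \ref{prop: removal} and \ref{prop: deformation}.

\subsection{Definition}

Let $T$ be a complex algebraic torus and let $L$ be a holomorphic $T$-torsor on $C$. For a space $W$ with an action of $T$ we write $W_L=(L\times W)/T$ for the associated bundle on $C$. Its sections are the equivariant maps $L\to W$.

Assume that $W$ is a smooth variety on which $T$ acts algebraically. Let $\Sec(W_L)$ be the complex space of holomorphic sections of $W_L$. For such a section $\sigma$, let $\cT_\sigma$ be the pullback by $\sigma$ of the vertical tangent bundle. For an effective divisor $D$ on $C$, with support $|D|$, let $W_L(D)$ be the manifold of sections of $W_L$ over the finite scheme $D$. We call its points \emph{jets}. By deformation theory \cite[Chapters I and II]{kollar}, if $H^1(C,\cT_\sigma(-D))=0$ then $\Sec(W_L)$ is smooth at $\sigma$ and the restriction map to $W_L(D)$ is a submersion at $\sigma$.

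For $H\subset\Sec(W_L)$ and $\varphi\in W_L(D)$, we let $H_\varphi$ be the set of sections in $H$ that restrict to $\varphi$. The space $\Gamma(W_L)_\varphi$ consists of the continuous sections that take the same values as $\varphi$ on $|D|$.

\begin{defi}\label{defi: flexible}
Let $m\geq 0$. An open subset $H\subset\Sec(W_L)$ is \emph{$(k,m)$-flexible} if the following hold for every effective divisor $D$ with $0\leq\deg D\leq m$.
\begin{enumerate}[1)]
\item We have $H^1(C,\cT_\sigma(-D))=0$ for every $\sigma\in H$.
\item The inclusion $H_\varphi\to\Gamma(W_L)_\varphi$ is a $k$-equivalence for every $\varphi\in W_L(D)$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem: linear}
Let $W$ be a linear representation of $T$, so that $W_L$ is a sum of line bundles. If they all have degree $\geq m+2g-1$, then $\Sec(W_L)$ is $(k,m)$-flexible.
\end{lem}

\begin{proof}
We have $H^1(C,W_L(-D))=0$ for $\deg D\leq m$. Hence $\Sec(W_L)_\varphi$ is a nonempty affine space, and so is $\Gamma(W_L)_\varphi$.
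\end{proof}

\subsection{Removing a subvariety}

\begin{prop}\label{prop: removal}
Let $\Theta\subset W$ be a closed $T$-invariant subvariety of complex codimension $\geq 2$. If $H\subset\Sec(W_L)$ is $(k,m+2k+1)$-flexible, then $H\cap\Sec((W\setminus\Theta)_L)$ is $(k,m)$-flexible in $\Sec((W\setminus\Theta)_L)$.
\end{prop}

\begin{proof}
The first condition of Definition \ref{defi: flexible} is inherited from $H$. For the second, let $\deg D\leq m$ and let $\varphi$ be a jet on $D$ that avoids $\Theta_L$. We view the complex manifold $P=H_\varphi$ as a family of sections of $W_L$, with $F=|D|$. For $q\leq 2k+1$ distinct points $c_1,\ldots,c_q$ of $C\setminus F$, flexibility applies to the divisor $D+c_1+\cdots+c_q$. It shows that $e_q$ is a submersion and that all the maps $P_w\to\Gamma_w$ are $k$-equivalences. We conclude by Proposition \ref{prop: inclusion exclusion} with $\Sigma=\Theta_L$.
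\end{proof}

\subsection{Deformation to the normal cone}\label{subsec: deformation}

For the rest of this section, $X$ is a simply connected smooth projective variety and $W\to X$ is a $T$-torsor. Let $Z_1,\ldots,Z_t\subset X$ be disjoint smooth connected closed subvarieties of complex codimension $\geq 2$, with union $Z$. Let $Y_a\subset W$ be the preimage of $Z_a$ and let $I_a$ be its ideal sheaf. We consider the deformation to the normal cone \cite[Chapter 5]{fulton}, with one parameter for each component:
$$\hW=\Spec_W\ \mathcal{O}_W[s_1,\ldots,s_t,\,I_1s_1^{-1},\ldots,I_ts_t^{-1}]\ .$$
It comes with morphisms $s:\hW\to\CC^t$ and $\pi:\hW\to W$. The torus $\hT=T\times(\CC^*)^t$ acts on it, the second factor rescaling the $s_a$.

Over the complement of the $Y_a$, the variety $\hW$ is a product with $(\CC^*)^t$. Near a point of $Y_a$, choose holomorphic coordinates $(z,x)$ on $W$ in which $Y_a=\{x=0\}$. Above this chart, $\hW$ has coordinates $(s,z,v)$, with $s_b\neq 0$ for $b\neq a$, and
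\begin{equation}\label{eq: coordinates}
\pi(s,z,v)=(z,s_av)\ .
\end{equation}
In particular $\hW$ is smooth and $s$ is a submersion. Let $\Theta\subset\hW$ be the closure of $(\CC^*)^t\times\bigcup_aY_a$. It is given by $v=0$ in the chart above, so it has complex codimension $\geq 2$.

\begin{lem}\label{lem: torsor}
The variety $\hW\setminus\Theta$ is a $\hT$-torsor over $\Bl_ZX$. The divisor $s_a=0$ is the preimage of the exceptional divisor above $Z_a$.
\end{lem}

\begin{proof}
On $\hW\setminus\Theta$ the ideal generated by $I_a$ is $(s_a)$, so $\pi$ lifts to the blow-up of $W$ along $\bigcup_a Y_a$. In coordinates the lift is $(s,z,v)\mapsto(z,s_av,[v])$, which is a $(\CC^*)^t$-torsor. The blow-up of $W$ is the pullback to $\Bl_ZX$ of the $T$-torsor $W$.
\end{proof}

\subsection{A topological model}

For a space $Y$ with open subsets $U_1,\ldots,U_t$ we define an open subset of $\CC^t\times Y$ by
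$$\cM(Y;U_\bullet)=\{(s,y)\, ,\ \mbox{at most one $s_a$ vanishes, and } y\in U_a \mbox{ if } s_a=0\}\ .$$
Choose closed tubular neighbourhoods of the $Z_a$ in $X$ that are pairwise disjoint. Let $\nu_a$ be their interiors and let $U_a\subset W$ be the preimage of $\nu_a$. We write $\cM=\cM(W;U_\bullet)$, which is a $\hT$-space.

\begin{lem}\label{lem: model}
\phantom{}
\begin{enumerate}[1)]
\item The equivariant map $(s,\pi):\hW\to\cM$ is a weak equivalence.
\item Let $O_a\subset O'_a$ be open subsets of a space $Y$. If these inclusions are weak equivalences, then so is $\cM(Y;O_\bullet)\to\cM(Y;O'_\bullet)$.
\end{enumerate}
\end{lem}

\begin{proof}
A map is a weak equivalence if it is one over the members of a finite open cover and over all their intersections. Let $G_a\subset\CC^t$ be the set where $s_b\neq 0$ for all $b\neq a$.
\begin{enumerate}[1)]
\item We cover $\cM$ by $(\CC^*)^t\times W$ and the pairwise disjoint sets $G_a\times U_a$. Over the first set the map is a homeomorphism. Identify $U_a$ with the normal bundle $N_a$ of $Y_a$, by a diffeomorphism that induces the identity on $Y_a$ and on its normal bundle. In coordinates it has the form $(z,v)\mapsto(z+O(|v|),v+O(|v|^2))$. By \eqref{eq: coordinates} it therefore lifts to a homeomorphism $G_a\times N_a\simeq\pi^{-1}(U_a)$. Over $G_a\times U_a$ our map becomes the self-map $(s,v)\mapsto(s,s_av)$ of $G_a\times N_a$, which is a homotopy equivalence.
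\item We cover both spaces by their parts above the sets $G_a$. Any two of these parts meet in $(\CC^*)^t\times Y$. The part of $\cM(Y;O_\bullet)$ above $G_a$ is the union of the open sets $(\CC^*)^t\times Y$ and $G_a\times O_a$, which meet in $(\CC^*)^t\times O_a$. On each piece the inclusion is a weak equivalence.\qedhere
\end{enumerate}
\end{proof}

The complement of $\cM$ in $\CC^t\times W$ only has real codimension two, which is too little for Proposition \ref{prop: inclusion exclusion}. The next lemma enlarges the neighbourhoods $\nu_a$ so as to gain two more. The factor $S^2$ is only there to increase the dimension.

\begin{lem}\label{lem: handles}
For each $a$ there is a closed subset $\Sigma_a\subset X\times S^2$ of codimension $\geq 2$, disjoint from $\nu_a\times S^2$, such that the inclusion $\nu_a\times S^2\to(X\times S^2)\setminus\Sigma_a$ is a homotopy equivalence.
\end{lem}

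\begin{proof}
The compact manifold $Q=(X\setminus\nu_a)\times S^2$ has dimension $\geq 6$ and connected boundary. It is simply connected, since $X$ is and $Z_a$ has real codimension $\geq 4$. Thus the pair $(Q,\partial Q)$ is $1$-connected. By a theorem of Wall \cite{wall}, if such a pair is $j$-connected and $j\leq\dim Q-4$, then $Q$ is obtained from a collar of $\partial Q$ by attaching handles of index $>j$. So there is a Morse function on $Q$ that is constant, minimal and regular along $\partial Q$, and whose critical points all have index $\geq 2$.

Choose a gradient, and let $\Sigma_a$ be the set of points whose downward trajectory converges to a critical point. It is the union of the ascending discs, and the disc of a critical point of index $\lambda$ has codimension $\lambda$. The remaining points of $Q$ flow down to $\partial Q$. They form an open subset of $Q$, which the flow deformation retracts onto $\partial Q$. Hence $(X\times S^2)\setminus\Sigma_a$ deformation retracts onto the closure of $\nu_a\times S^2$.
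\end{proof}

\subsection{Effective divisors and continuous sections}\label{subsec: positivity}

Let $\hL$ be a holomorphic $\hT$-torsor on $C$. It consists of a $T$-torsor $L$ and of line bundles $L_1,\ldots,L_t$, such that $s_a$ sends sections of $\hW_{\hL}$ to sections of $L_a$. We set $n_a=\deg L_a$.

Fix an effective divisor $D$ with support $F$, and a jet $\varphi\in\hW_{\hL}(D)$. The images of $\varphi$ in $W_L$ and in $\cM_{\hL}$ will also be denoted by $\varphi$. Let $V$ be the affine space of tuples $s=(s_1,\ldots,s_t)$ of holomorphic sections of the $L_a$ that restrict to $s\circ\varphi$ on $D$. Let $V^\times\subset V$ be the open set where no $s_a$ is identically zero. We define
$$\mathcal{S}=\{(s,\sigma)\in V^\times\times\Gamma(W_L)_\varphi\, ,\ \sigma(c)\in(U_a)_L\mbox{ whenever }s_a(c)=0\}\ .$$
This is an open subset of $V^\times\times\Gamma(W_L)_\varphi$. Since the $U_a$ are disjoint, it is also the subspace of $\Gamma(\cM_{\hL})_\varphi$ where $s\in V^\times$. It plays the role of the semi-topological model of \cite{dastosteson}.

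\begin{prop}\label{prop: positivity}
If $n_a\geq\deg D+2k+2g$ for all $a$, then $\mathcal{S}\to\Gamma(\cM_{\hL})_\varphi$ is a $k$-equivalence.
\end{prop}

\begin{proof}
Let $W'=W\times S^2$, with trivial action on $S^2$. We extend $\varphi$ by a base point of $S^2$, so that $\Gamma(W'_L)_\varphi=\Gamma(W_L)_\varphi\times G$, where $G$ is the space of maps $C\to S^2$ that send $F$ to the base point. Let $U'_a\subset W'$ be the preimage of the open set $(X\times S^2)\setminus\Sigma_a$ of Lemma \ref{lem: handles}. The inclusion $U_a\times S^2\to U'_a$ is a weak equivalence.

Set $\cM'=\cM(W';U'_\bullet)$. Its complement in $\CC^t\times W'$ is the union of the sets $\{s_a=s_b=0\}$ for $a\neq b$ and of the sets $\{s_a=0\}\times(W'\setminus U_a')$. It is closed, $\hT$-invariant, and has codimension $\geq 4$.

Consider the family $P=V\times\Gamma(W'_L)_\varphi$ of sections of $(\CC^t\times W')_{\hL}$. Since $n_a-\deg D-(2k+1)\geq 2g-1$, the elements of $V$ take arbitrary values at any $2k+1$ points of $C\setminus F$. By Lemma \ref{lem: ample} the family $P$ is $(2k+1)$-ample. For $q\leq k$, each map $P_w\to\Gamma_w$ is the product of an inclusion of nonempty affine spaces with an identity map, hence a homotopy equivalence. Proposition \ref{prop: inclusion exclusion} shows that $P^\circ\to\Gamma(\cM'_{\hL})_\varphi$ is a $k$-equivalence.

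Let $\mathcal{S}'\subset P^\circ$ be the part that lies above $V^\times$. The set $V\setminus V^\times$ has real codimension at least $2\min_a(n_a-\deg D-g+1)>k$. By Remark \ref{rem: general position}, the inclusion $\mathcal{S}'\to P^\circ$ is a $k$-equivalence. Therefore the bottom arrow of the following commutative square is a $k$-equivalence.
$$\xymatrix{
\mathcal{S}\times G\ar[r]\ar[d] & \Gamma(\cM_{\hL})_\varphi\times G\ar[d]\\
\mathcal{S}'\ar[r] & \Gamma(\cM'_{\hL})_\varphi
}$$

The right arrow is a weak equivalence, because $\cM\times S^2\to\cM'$ is one by Lemma \ref{lem: model}. The left arrow is a map between tame spaces over $V^\times$, and we look at the fibres over a point $s$. If two of the $s_a$ have a common zero, both fibres are empty. Otherwise we evaluate at the finitely many zeros of the $s_a$ that are not in $F$; at the zeros in $F$ the conditions hold automatically. The two fibres are the preimages, under this evaluation fibration, of a product of copies of the $U_a\times S^2$ and of the corresponding product of copies of the $U'_a$. The map between them is thus a weak equivalence. By Proposition \ref{prop: fibrewise} the left arrow is a homology isomorphism.

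It follows that the top arrow is a $k$-equivalence. The map of the statement is a retract of it.
\end{proof}

\subsection{Flexibility of the deformation}

Given an open set $H\subset\Sec(W_L)$, let $\hH\subset\Sec(\hW_{\hL})$ be the open set of sections $\hs$ such that $\sigma=\pi\circ\hs$ belongs to $H$ and none of the $s_a\circ\hs$ is identically zero. We abbreviate $s_a\circ\hs$ to $s_a$ and denote its divisor by $A_a$. By \eqref{eq: coordinates}, a point of $\hH$ is the same thing as a tuple of nonzero sections $s_a\in H^0(C,L_a)$, together with a section $\sigma\in H$ that maps the scheme $A_a$ into $(Y_a)_L$ for every $a$. This forces the $A_a$ to be disjoint. We write $A=\sum_aA_a$ and $n=\sum_an_a$.

\begin{prop}\label{prop: deformation}
Assume that $H$ is $(k,m+n)$-flexible and that $n_a\geq m+2k+2g$ for all $a$. Then $\hH$ is $(k,m)$-flexible.
\end{prop}

\begin{proof}
Let $D$ be an effective divisor of degree $\leq m$, let $\varphi\in\hW_{\hL}(D)$, and keep the notation of \S\ref{subsec: positivity}.
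\begin{enumerate}[a)]
\item We check the vanishing condition. For $\hs\in\hH$, the differential of $s$ gives an exact sequence
$$0\longrightarrow\cT'\longrightarrow\cT_{\hs}\longrightarrow\textstyle\bigoplus_aL_a\longrightarrow 0\ .$$
The map $d\pi:\cT'\to\cT_\sigma$ is an isomorphism outside $A$. Near $A_a$ it reads $(\dot z,\dot v)\mapsto(\dot z,s_a\dot v)$, by \eqref{eq: coordinates}. So it is injective and its image contains $\cT_\sigma(-A)$. Thus $\cT_\sigma(-A-D)$ is a subsheaf of $\cT'(-D)$ with torsion quotient, and the flexibility of $H$ gives $H^1(C,\cT'(-D))=0$.

We also have $H^1(C,L_a(-D))=0$ for degree reasons, hence $H^1(C,\cT_{\hs}(-D))=0$. In addition, $H^0(C,\cT_{\hs}(-D))\to\bigoplus_aH^0(C,L_a(-D))$ is surjective. This says that $\hH_\varphi\to V^\times$ is a submersion.

\item We show that the map $\hH_\varphi\to\mathcal{S}$, $\hs\mapsto(s,\sigma)$, is a $k$-equivalence. Both spaces are tame over $V^\times$, so by Proposition \ref{prop: fibrewise} it suffices to treat the fibres over a point $s$. They are both empty unless the $A_a$ are disjoint, which we assume.

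The fibre of $\hH_\varphi$ is the preimage under $H\to W_L(D+A)$ of a submanifold $J=\prod_cJ_c$, where $c$ runs over $|D+A|$. Let $\delta$ and $\mu$ be the multiplicities of $c$ in $D$ and in $A$, and let $u$ be a local parameter at $c$. The factor $J_c$ is as follows.
\begin{itemize}
\item If $\mu=0$, it consists of the single jet $\pi\circ\varphi$.
\item If $\delta=0$ and $c\in|A_a|$, it is the manifold of jets modulo $u^\mu$ of sections of $(Y_a)_L$. Evaluation at $c$ is a homotopy equivalence from $J_c$ to the fibre of $(Y_a)_L$, hence to the fibre of $(U_a)_L$.
\item If $\delta>0$ and $c\in|A_a|$, write $\varphi=(s,z_0,v_0)$ modulo $u^\delta$ in the coordinates \eqref{eq: coordinates}. Then $J_c$ consists of the jets $(z,x)$ modulo $u^{\delta+\mu}$ with $z\equiv z_0$ modulo $u^\delta$ and $x\equiv s_av_0$ modulo $u^{\delta+\mu}$. It is an affine space, all of whose elements have the same value at $c$.
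\end{itemize}

Let $\Gamma_J$ be the space of pairs $(\psi,\sigma)$ with $\psi\in J$ and $\sigma\in\Gamma(W_L)_\psi$. It is a locally trivial bundle over $J$. Since $\deg(D+A)\leq m+n$, the fibre of $\hH_\varphi$ maps to $J$ by a submersion, and its map to $\Gamma_J$ is a $k$-equivalence over each point of $J$. By Proposition \ref{prop: fibrewise} this map is a $k$-equivalence.

Finally, evaluation on $|A|\setminus F$ makes the fibre $\mathcal{S}_s$ a fibration over a product of fibres of the bundles $(U_a)_L$. By the list above, the map from $J$ to this product is a homotopy equivalence, and $\Gamma_J$ is the pullback of $\mathcal{S}_s$ along it. So $\Gamma_J\to\mathcal{S}_s$ is a weak equivalence, and the claim follows.

\item We conclude with the commutative square
$$\xymatrix{
\hH_\varphi\ar[r]\ar[d] & \Gamma(\hW_{\hL})_\varphi\ar[d]\\
\mathcal{S}\ar[r] & \Gamma(\cM_{\hL})_\varphi
}$$
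The left arrow is a $k$-equivalence by b), and the bottom arrow is one by Proposition \ref{prop: positivity}. The right arrow is a weak equivalence by Lemma \ref{lem: model}. Hence the top arrow is a $k$-equivalence.\qedhere
\end{enumerate}
\end{proof}

\section{The main theorem}\label{sec: main}

\subsection{Towers of blow-ups}\label{subsec: towers}

Let $X_0$ be a smooth projective toric variety of positive dimension. For $1\leq i\leq r$, let $X_i$ be the blow-up of $X_{i-1}$ along a smooth closed subvariety whose components have codimension $\geq 2$. We set $X=X_r$, and define the sets of divisors $\cE_0,\ldots,\cE_r$ and the function $\ell$ as in the introduction. The \emph{exceptional locus} is the union of the divisors in $\cE_1,\ldots,\cE_r$. Each $X_i$ is simply connected, and $H_2(X_i,\ZZ)$ is a lattice dual to $\Pic(X_i)$.

A class $\beta\in H_2(X,\ZZ)$ is given by its image in $H_2(X_0,\ZZ)$ and by its degrees on the divisors in $\cE_1,\ldots,\cE_r$, and these data can be chosen freely. A complete intersection of ample divisors on $X_0$ has positive degree on every invariant divisor. By choosing the degrees in the order $i=r,\ldots,0$ in \eqref{eq: ell}, we see that the open cone $\ell>0$ is nonempty. On this cone all the degrees $E\cdot\beta$ are positive.

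By Cox's construction \cite{cox}, there is a linear representation of a torus $T_0$, with one coordinate for each invariant prime divisor of $X_0$, in which the complement $W_0$ of an invariant closed set of complex codimension $\geq 2$ is a $T_0$-torsor over $X_0$. Each coordinate cuts out the preimage of the corresponding divisor. Applying Lemma \ref{lem: torsor} repeatedly, we get tori $T_i$ and $T_i$-torsors $W_i\to X_i$, with $W_i$ open in $\hW_{i-1}$. The associated line bundles identify the character group of $T_i$ with $\Pic(X_i)$. We write $T=T_r$ and $W=W_r$.

A $T$-torsor on $C$ has \emph{type $\beta$} if it is topologically isomorphic to $f^*W$ for a continuous map $f$ of class $\beta$. The type of $f^*W$ determines the class of $f$.

\subsection{The main theorem}

Let $D$ be an effective divisor on $C$, possibly zero, and let $\varphi:D\to X$ be a morphism of schemes. We denote by $\Hol^\circ_\beta(C,X)_\varphi$ the space of holomorphic maps of class $\beta$ that restrict to $\varphi$ and whose image is not contained in the exceptional locus. We denote by $\Map_\beta(C,X)_\varphi$ the space of continuous maps of class $\beta$ that take the same values as $\varphi$ on $|D|$.

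\begin{thm}\label{thm: main}
Let $k\geq 1$ and assume that
\begin{equation}\label{eq: hypothesis}
\ell(\beta)\geq(r+1)(2k+1)+2g-1+\deg D\ .
\end{equation}
Then $\Hol^\circ_\beta(C,X)_\varphi$ is a complex manifold, and the inclusion
$$\Hol^\circ_\beta(C,X)_\varphi\longrightarrow\Map_\beta(C,X)_\varphi$$
is a $k$-equivalence.
\end{thm}

\begin{proof}
The proof has three steps.
\begin{enumerate}[a)]
\item We work with a fixed holomorphic $T$-torsor $L$ of type $\beta$. It induces a $T_i$-torsor for each $i$, which we still denote by $L$. Let $H_i\subset\Sec((W_i)_L)$ be the open set of sections whose image in $X_i$ is not contained in the exceptional locus of $X_i\to X_0$. We set
$$N_j=\sum_{E\in\cE_j}E\cdot\beta\qquad\mbox{and}\qquad m_i=\deg D+(r-i)(2k+1)+\sum_{j>i}N_j\ ,$$
and prove by induction on $i$ that $H_i$ is $(k,m_i)$-flexible.

The line bundles attached to the Cox coordinates have degrees $E\cdot\beta$ for $E\in\cE_0$. By \eqref{eq: hypothesis} these are at least $(m_0+2k+1)+2g-1$. The case $i=0$ follows from Lemma \ref{lem: linear} and Proposition \ref{prop: removal}.

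Let $i\geq 1$ and put $m=m_i+2k+1$, so that $m_{i-1}=m+N_i$. The line bundles introduced by the $i$-th blow-up have degrees $E\cdot\beta$ for $E\in\cE_i$. Since $r-i+2\leq r+1$, the hypothesis \eqref{eq: hypothesis} gives
$$E\cdot\beta\geq\sum_{j>i}N_j+(r-i+2)(2k+1)+2g-1+\deg D=m+2k+2g\ .$$
By Proposition \ref{prop: deformation}, the space $\hH_{i-1}$ is $(k,m)$-flexible. By Lemma \ref{lem: torsor}, $H_i$ consists of the sections in $\hH_{i-1}$ that avoid $\Theta$. Proposition \ref{prop: removal} shows that $H_i$ is $(k,m_i)$-flexible. In particular $H_r$ is $(k,\deg D)$-flexible.

\item We let the torsor vary. The holomorphic $T$-torsors of type $\beta$ are parametrized by a product $\mathcal{P}$ of components of the Picard scheme of $C$. We choose a Poincar\'e torsor on $\mathcal{P}\times C$ and identify each point of $\mathcal{P}$ with the corresponding torsor $L$.

Let $\widetilde{H}$ be the space of pairs $(L,\sigma)$, where $L\in\mathcal{P}$ and $\sigma$ is a holomorphic section of $W_L$ whose projection to $X$ lies in $\Hol_\beta^\circ(C,X)_\varphi$. Let $\widetilde{\Gamma}$ be defined in the same way with continuous sections and $\Map_\beta(C,X)_\varphi$. Let $B$ be the manifold of pairs $(L,\psi)$ where $\psi\in W_L(D)$ lifts $\varphi$. Let $B_0$ be the analogous manifold for the reduced divisor $|D|$. The map $B\to B_0$ is a bundle with contractible fibres, and $\widetilde{\Gamma}\to B_0$ is a locally trivial bundle.

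By a) we have $H^1(C,\cT_\sigma(-D))=0$ at every point of $\widetilde{H}$. Hence $\sigma$ follows any deformation of $L$ and of $\psi$, so $\widetilde{H}$ is a manifold and $\widetilde{H}\to B$ is a submersion. Again by a), the map $\widetilde{H}\to\widetilde{\Gamma}\times_{B_0}B$ is a $k$-equivalence on each fibre over $B$. Proposition \ref{prop: fibrewise} implies that $\widetilde{H}\to\widetilde{\Gamma}$ is a $k$-equivalence.

\item We divide by the torus. The map $\widetilde{H}\to\widetilde{\Gamma}$ is equivariant for the action of $T$ through $W$. By the Serre spectral sequence, the map of homotopy quotients $\widetilde{H}_{hT}\to\widetilde{\Gamma}_{hT}$ is a $k$-equivalence.

A section of $W_L$ is the same thing as a map $f:C\to X$ together with an isomorphism $L\simeq f^*W$. Thus $\widetilde{H}\to\Hol^\circ_\beta(C,X)_\varphi$ is a principal $T$-bundle. Its base is therefore a manifold, and is weakly equivalent to $\widetilde{H}_{hT}$.

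Similarly, $\widetilde{\Gamma}\to\Map_\beta(C,X)_\varphi$ is a locally trivial bundle. Its fibre $\Phi$ over $f$ is the space of pairs formed by $L\in\mathcal{P}$ and a continuous isomorphism $L\simeq f^*W$. The projection $\Phi\to\mathcal{P}$ is a principal bundle for the group $\Map(C,T)$, whose identity component retracts onto the constant maps $T$. The space $\mathcal{P}$ is aspherical, and the connecting map
$$\pi_1(\mathcal{P})\longrightarrow\pi_0\Map(C,T)=H^1(C,\pi_1T)$$
is the standard isomorphism given by the first Chern class of the Poincar\'e torsor. So the inclusion of an orbit $T\to\Phi$ is a weak equivalence, and $\Phi_{hT}$ is weakly contractible. Hence $\widetilde{\Gamma}_{hT}\to\Map_\beta(C,X)_\varphi$ is a weak equivalence, which proves the theorem.\qedhere
\end{enumerate}
\end{proof}

\begin{rem}
Curves in the exceptional locus are discarded in the same way as accumulating subvarieties are in Manin's conjecture, and they can form components of excess dimension. For example, let $Z\subset\PP^3\subset\PP^4$ be a smooth quartic surface that contains a line, and let $X=\Bl_Z\PP^4$. The normal bundle of $Z$ restricts to $\mathcal{O}(1)\oplus\mathcal{O}(4)$ on the line. For $0<n<d$, consider maps $\PP^1\to X$ of degree $d$ and of degree $n$ on the exceptional divisor. Those that lie above the line depend on $7d-2n+2$ parameters, while the expected dimension is $5d-n+4$.
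\end{rem}

\subsection{Special cases}

\subsubsection{Blow-ups of projective space}

Let $X$ be the blow-up of $\PP^N$ along disjoint smooth connected subvarieties $Z_1,\ldots,Z_t$ of codimension $\geq 2$. We write $\beta=(d,n_1,\ldots,n_t)$ for the degrees on the hyperplane class and on the exceptional divisors. The case $r=1$ and $D=0$ of Theorem \ref{thm: main} reads as follows.

\begin{coro}\label{coro: projective}
If $n_1,\ldots,n_t$ and $d-\sum_an_a$ are all at least $4k+2g+1$, then the inclusion $\Hol^\circ_\beta(C,X)\to\Map_\beta(C,X)$ is a $k$-equivalence.
\end{coro}

\begin{rem}
Suppose that the $Z_a$ are points, so that $\Hol^\circ_\beta=\Hol_\beta$ for $d>0$. Let $\Map^+_\beta(C,X)$ be the space of continuous maps that meet the exceptional divisors in finitely many points, with positive local multiplicities. Das and Tosteson prove that $\Hol_\beta\to\Map^+_\beta$ is a homology isomorphism in degrees less than $d-\sum_an_a-2g-2$ \cite[Theorem 1.1]{dastosteson}. They ask whether $\Map_\beta^+\to\Map_\beta$ is a homology isomorphism in any given degree once the $n_a$ are large \cite[\S 1.5.2]{dastosteson}. Together with their theorem, Corollary \ref{coro: projective} gives a positive answer when $d-\sum_an_a$ is large as well.
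\end{rem}

\subsubsection{Rational surfaces}

For surfaces no curve has to be discarded.

\begin{coro}
Let $X$ be a smooth projective rational surface. There is a nonempty open cone in $H_2(X,\RR)$ with the following property. For every integral class $\beta$ in this cone, every $C$ and every $j$, the map
$$H_j(\Hol_{n\beta}(C,X),\ZZ)\longrightarrow H_j(\Map_{n\beta}(C,X),\ZZ)$$
is an isomorphism as soon as $n$ exceeds a bound that is linear in $j$ and $g$.
\end{coro}

\begin{proof}
The surface $X$ is obtained from $\PP^2$ or from a Hirzebruch surface by successively blowing up points, and these surfaces are toric. We take the cone $\ell>0$. A class in this cone has nonzero image in $H_2(X_0,\ZZ)$, whereas the exceptional locus maps to a finite subset of $X_0$. So $\Hol^\circ_{n\beta}=\Hol_{n\beta}$, and we apply Theorem \ref{thm: main} with $k=j+1$, using $\ell(n\beta)=n\ell(\beta)$.
\end{proof}

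\subsubsection{Double loop spaces}

Take $C=\PP^1$ and let $D$ be one point. Then $\Map_\beta(C,X)_\varphi$ is a component of $\Omega^2X$, and all components are homotopy equivalent to the component $\Omega^2_0X$ of the constant map. Theorem \ref{thm: main} thus yields homological stability for spaces of based rational curves.

\begin{coro}
For $X$ as in \S\ref{subsec: towers}, any base point $\varphi\in X$, and $\ell(\beta)\geq(r+1)(2j+3)$, we have
$$H_j(\Hol^\circ_\beta(\PP^1,X)_\varphi,\ZZ)\simeq H_j(\Omega_0^2X,\ZZ)\ .$$
\end{coro}

The projective wonderful models of subspace arrangements \cite{dcp} and the moduli spaces $\overline{M}_{0,n}$ \cite{kapranov} are obtained from projective space by successive blow-ups along smooth centres. This corollary, like Theorem \ref{thm: main}, therefore applies to all of them.

\end{document}
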